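\documentclass{amsart}
\usepackage{amsmath,amsthm,amsfonts,amssymb}

\numberwithin{equation}{section}

\newcommand{\bh}{{\mathbb H}}
\newcommand{\br}{{\mathbb R}}
\newcommand{\bc}{{\mathbb C}}
\newcommand{\bz}{{\mathbb Z}}
\newcommand{\cd}{{\mathcal D}}
\newcommand{\cl}{{\mathcal L}}
\newcommand{\cu}{{\mathcal U}}
\newcommand{\cw}{{\mathcal W}}
\newcommand{\eps}{\varepsilon}
\newcommand{\subc}{\underline{\delta}}
\newcommand{\supc}{\overline{\delta}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{Assump}[thm]{Assumption}

\begin{document}
\title[Tangential dimensions and Marstrand's theorem]
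{Tangential dimensions and Marstrand's density theorem in the Heisenberg groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Marstrand's density theorem is proved for the Heisenberg groups with the Carnot--Carath\'eodory distance, and for doubling metric spaces which have such a group as their only tangent set. More generally, if a measure on such a space has a positive and finite density with respect to an arbitrary gauge function, then its upper and lower tangential dimensions are integers. The theorem depends on the distance: for every non-integer $s>1$ we construct a homogeneous distance on a Heisenberg group, and a measure which gives mass exactly $r^{s}$ to every ball of radius $r$ centered in its support.
\end{abstract}

\maketitle

\section{Introduction.}

A fractal measure usually has two visible features: its dimension is not an integer, and the mass of small balls oscillates around a power of the radius. Marstrand \cite{Mar} proved that in Euclidean space the first feature forces the second. If a Radon measure $\mu$ satisfies
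\begin{equation}\label{density}
0<\lim_{r\to0}\frac{\mu(B(x,r))}{r^{s}}<\infty
\end{equation}
on a set of positive measure, then $s$ is an integer. This is the starting point of Preiss's rectifiability theorem \cite{Pr}.

Condition (\ref{density}) does not survive a bi-Lipschitz change of distance, so the question has to be asked anew in each geometry. After normed spaces, the first cases to consider are the Carnot groups with their Carnot--Carath\'eodory distances, since these are the tangent sets, at almost every point, of doubling geodesic spaces with unique tangents \cite{LD}. The simplest non-Abelian ones are the Heisenberg groups $\bh^{n}$.

For normed spaces, Marstrand's theorem was obtained by Lorent \cite{Lo} for polytopes and $s\leq2$, and by Del Nin and Merlo \cite{DM} in the plane. The work closest to ours is that of Chousionis and Tyson \cite{CT}, who proved it in $\bh^{n}$ for the Kor\'anyi distance; for that distance Merlo \cite{Me} later proved rectifiability in codimension one. The proof in \cite{CT} follows Kirchheim and Preiss \cite{KP}, and uses the fact that the fourth power of the Kor\'anyi distance is a polynomial. The Carnot--Carath\'eodory distance is transcendental and is not differentiable along the center, and its balls are not convex. To our knowledge, Marstrand's theorem was not known for the geodesic distance of any non-Abelian Carnot group, and no homogeneous distance on a Carnot group was known for which it fails. The possible sensitivity of the theorem to bi-Lipschitz changes was pointed out in \cite{CT}.

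We prove Marstrand's theorem for the Carnot--Carath\'eodory distance of $\bh^{n}$, for every $n$. In fact $r^{s}$ may be replaced in (\ref{density}) by an arbitrary function $h(r)$, as in \cite[Section 6]{Pr}. The dimension may then vary with the scale, and the extreme values of its oscillation are the lower and upper tangential dimensions $\subc$, $\supc$ of Guido and Isola \cite{GI1,GI2}. Theorem \ref{main} states that, if $\mu(E)>0$,
$$
0<\lim_{r\to0}\frac{\mu(B(x,r))}{h(r)}<\infty\ \text{ on }E
\quad\Longrightarrow\quad
\subc_{\mu}(x),\ \supc_{\mu}(x)\in\bz\ \text{ on }E.
$$
Only the tangent sets of the ambient space matter, so the result also holds, for instance, on every compact three-dimensional contact sub-Riemannian manifold. Under (\ref{density}) we also find flat tangent measures almost everywhere in $\bh^{n}$ (Corollary \ref{flat}).

The proof begins, as Marstrand's does, by blowing up until the measure lies in a subgroup of least dimension. There the mass of a ball turns out to be stationary to infinite order under vertical displacements of its center. The new step is to continue the displacement to complex values and to send it to infinity along the imaginary axis. The resulting asymptotic expansion forces the support to be a union of vertical lines, and the problem becomes Euclidean.

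Some specific property of the distance has to be used. In Theorem \ref{counter} we show that, for every non-integer $s>1$ and all large $n$, there are a homogeneous distance on $\bh^{n}$ and a measure $\mu$ with
$$
\mu(B(x,r))=r^{s},\qquad x\in\supp\mu,\quad r>0.
$$
This distance is left invariant, scales with the dilations, and is bi-Lipschitz equivalent to the Carnot--Carath\'eodory one. For $s<2$ the support of $\mu$ is a tangent set of a self-similar Cantor set.

\section{Tangent measures and tangential dimensions}

We write $\bh^{n}=\bc^{n}\times\br$, with product and dilations
$$
(z,t)(z',t')=(z+z',\,t+t'+2\im\langle z,z'\rangle),\qquad D_{r}(z,t)=(rz,r^{2}t).
$$
The center $\{z=0\}$ is called the {\it axis}, and its cosets are the {\it vertical lines}. By a {\it homogeneous subgroup} we mean either $V\times\br$, with $V$ a real subspace of $\bc^{n}$, or $V\times\{0\}$, with $V$ isotropic for $\im\langle\cdot,\cdot\rangle$. The latter are called {\it horizontal}.

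Let $d$ be the Carnot--Carath\'eodory distance, and set
\begin{equation}\label{UP}
U(\theta)=\frac{\sin^{2}\theta}{\theta^{2}},\qquad
P(\theta)=\frac{\theta-\sin\theta\cos\theta}{\theta^{2}},\qquad g=P+iU.
\end{equation}
For $x=(z,t)$ we shall always write
$$
N=d(0,x)^{2},\qquad u=|z|^{2},\qquad \zeta=t+iu.
$$
Let us recall (see e.g. \cite{BGG}) that, for $x\neq0$, the numbers $N>0$ and $\theta\in[-\pi,\pi]$ are uniquely determined by
\begin{equation}\label{cc}
\zeta=N g(\theta).
\end{equation}
In particular $N$ is comparable with $|\zeta|$, and $d$ is Euclidean on horizontal subgroups. The properties of $N$ and $g$ that we need are proved in the Appendix.

Balls are open, and measures are non-zero Radon measures. A measure $\nu$ is {\it uniformly distributed}, with {\it distribution function} $f$, if $\nu(B(x,r))=f(r)$ for all $x\in\supp\nu$ and $r>0$. In $\bh^{n}$ a covering argument gives $f(2r)\leq Cf(r)$, so $f$ has polynomial growth. We say that $\nu$ has {\it exponent} $s$ if $\log f(r)/\log r\to s$ as $r\to0$. Two known facts will be used.

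\begin{prop}\label{known}
$(i)$ {\rm\cite[Theorem 1.4]{KP}} A uniformly distributed measure on a Euclidean space coincides, near some point of its support, with a constant multiple of the volume of an analytic submanifold. In particular it has an integer exponent.

$(ii)$ {\rm(Christensen, see \cite[Theorem 3.4]{Mat1})} Two uniformly distributed measures on $\bh^{n}$ with the same support are proportional.
\end{prop}

\begin{dfn}[\cite{GI2}]
The lower and upper {\it tangential dimensions} of a measure $\mu$ on a metric space, at $x\in\supp\mu$, are
\begin{align*}
\subc_{\mu}(x)&=\liminf_{\lambda\to0}\liminf_{r\to0}
\frac{\log\big(\mu(B(x,r))/\mu(B(x,\lambda r))\big)}{\log1/\lambda},\\
\supc_{\mu}(x)&=\limsup_{\lambda\to0}\limsup_{r\to0}
\frac{\log\big(\mu(B(x,r))/\mu(B(x,\lambda r))\big)}{\log1/\lambda}.
\end{align*}
\end{dfn}

Tangent sets of a metric space are the pointed Gromov--Hausdorff limits of its magnifications, as in \cite{GI1}. Our setting is the following.

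\begin{Assump}\label{ass}
$X$ is a proper doubling metric space whose only tangent set, at every point, is $(\bh^{n},d)$. Moreover $\mu$ is a measure on $X$, $h$ is a positive function on $(0,\infty)$, and the set $E$ of the points where
$$
\Theta(x)=\lim_{r\to0}\frac{\mu(B(x,r))}{h(r)}
$$
exists in $(0,\infty)$ has positive measure.
\end{Assump}

Besides $\bh^{n}$ itself, compact three-dimensional contact sub-Riemannian manifolds and the standard sub-Riemannian spheres $S^{2n+1}$ are admissible spaces \cite{Be}. We may replace $h$ by $\mu(B(x_{0},\cdot))$ for some $x_{0}\in E$, and so assume that $h$ is non-decreasing and left continuous. On $E$ the tangential dimensions are constant, since they can be computed from $h$.

\begin{lem}\label{tangents}
Under Assumption \ref{ass}, $h(2r)\leq Ch(r)$ for small $r$. For almost every $x\in E$, every sequence $r_{i}\to0$ has a subsequence along which the spaces $(r_{i}^{-1}X,x)$, with the measures $\mu/(\Theta(x)h(r_{i}))$, converge to $(\bh^{n},0)$ with a uniformly distributed measure. Its distribution function is the limit in $L^{1}_{loc}$ of $h(r_{i}\,\cdot)/h(r_{i})$.
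\end{lem}

\begin{proof}
By the theorems of Egorov and Lusin, $E$ is exhausted up to a null set by compact sets $K$ of positive measure, on which $\Theta$ is continuous and the limit defining it is uniform. Let $x_{1},\dots,x_{M}$ be a maximal $r$-separated subset of $K$. The balls $B(x_{j},r)$ cover $K$, and the balls $B(x_{j},2r)$ have bounded overlap. Hence, for small $r$, $Mh(r)\geq c$ and $Mh(2r)\leq C$, which is the first claim.

Let $K_{\eta}$ be the set of $x\in K$ with $\limsup_{r\to0}\mu(B(x,r)\setminus K)/h(r)>\eta$. By the $5r$-covering lemma and the first claim, $\mu(K_{\eta})\leq C\eta^{-1}\mu(O\setminus K)$ for every open $O\supset K$. So $\mu(B(x,r)\setminus K)=o(h(r))$ for almost every $x\in K$.

At such a point the rescaled measures are locally uniformly bounded, and a subsequence converges to a measure $\nu$ on $\bh^{n}$. The rescaled restrictions to $K$ have the same limit. Therefore every $y\in\supp\nu$ is a limit of points $y_{i}\in r_{i}^{-1}K$, and $y_{i}\to x$ in $X$. Since $\mu(B(y_{i},\rho r_{i}))/h(\rho r_{i})\to\Theta(x)$ uniformly for bounded $\rho$, the function $\nu(B(y,\cdot))$ is the limit of $h(r_{i}\,\cdot)/h(r_{i})$, whatever $y$ is.
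\end{proof}

For a measure $\nu$ on $\bh^{n}$, let $\nu_{x,r}$ be its image under $y\mapsto D_{1/r}(x^{-1}y)$. A {\it tangent measure} of $\nu$ at $x$ is a non-zero vague limit of $c_{i}\nu_{x,r_{i}}$, with $c_{i}>0$ and $r_{i}\to0$.

\begin{dfn}
A non-empty family $\cu$ of uniformly distributed measures on $\bh^{n}$, all with the same distribution function, is {\it stable} if every $\nu\in\cu$ has, at every point of its support, a tangent measure belonging to $\cu$.
\end{dfn}

\begin{prop}\label{stable}
Under Assumption \ref{ass}, let $s$ be the value of $\subc_{\mu}$ or of $\supc_{\mu}$ on $E$. Then there is a stable family of measures with exponent $s$.
\end{prop}

\begin{proof}
For a non-decreasing function $f$ set $\tilde f(r)=\int_{1}^{2}f(\lambda r)\,d\lambda$. Let $\Omega$ be the set of limit points in $L^{1}_{loc}$ of $h(r\,\cdot)/\tilde h(r)$, as $r\to0$. Since $h$ is doubling, $\Omega$ is compact, and
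$$
Tf=f(\cdot/e)/\tilde f(1/e),\qquad \varphi(f)=-\log\tilde f(1/e)
$$
define a continuous map of $\Omega$ into itself and a continuous function on $\Omega$. The Birkhoff sums are $\varphi_{k}(f)=\sum_{j<k}\varphi(T^{j}f)=-\log\tilde f(e^{-k})$. Using the doubling property again,
$$
\supc_{\mu}=\lim_{k}\frac1k\max_{\Omega}\varphi_{k},\qquad
\subc_{\mu}=\lim_{k}\frac1k\min_{\Omega}\varphi_{k}.
$$
By averaging along extremal orbits, these limits are the maximum and the minimum of the integral of $\varphi$ over invariant probability measures. Both are attained at ergodic measures. The theorems of Birkhoff and Poincar\'e then give $f\in\Omega$ such that $\log f(r)/\log r\to s$ as $r\to0$, and $T^{k_{i}}f\to f$ for some $k_{i}\to\infty$.

Take $f$ left continuous, and let $\cu$ consist of all uniformly distributed measures with distribution function $f$. It is not empty, by Lemma \ref{tangents}. If $\nu\in\cu$, $x\in\supp\nu$ and $r_{i}=e^{-k_{i}}$, then $\nu_{x,r_{i}}/\tilde f(r_{i})$ has distribution function $T^{k_{i}}f$ and contains $0$ in its support. So a subsequence converges to an element of $\cu$.
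\end{proof}

\section{Uniformly distributed measures}

\subsection{Vertical derivatives}

Let $\cd$ be the space of smooth compactly supported functions on $[0,\infty)$ which are constant near $0$. For $\phi\in\cd$, Lemma \ref{basic} shows that all the derivatives $\partial_{t}^{j}[\phi(N)]$ are continuous on $\bh^{n}$. It also shows that $\phi(N)$ is smooth outside a compact subset of the axis which does not contain $0$. Given a uniformly distributed measure $\nu$, the function
$$
F_{\phi}(x)=\int\phi(N(x^{-1}y))\,d\nu(y)
$$
is constant on $\supp\nu$, and has continuous derivatives of all orders in $t$.

\begin{dfn}
The measure $\nu$ is {\it vertically stationary} at $x$ if $\partial_{t}^{j}F_{\phi}(x)=0$ for all $j\geq1$ and $\phi\in\cd$.
\end{dfn}

\begin{prop}\label{stationary}
A stable family $\cu$ contains either a measure carried by a horizontal subgroup, or a measure which is vertically stationary at every point of its support.
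\end{prop}

\begin{proof}
Suppose that no element of $\cu$ is carried by a horizontal subgroup. Choose $V$ of least dimension such that $V\times\br$ carries some $\nu\in\cu$, and set $\Sigma=\supp\nu$. All functions are restricted to $V\times\br$.

We first show that, if $O$ is open and $H$ is smooth near $\Sigma\cap O$ and constant on $\Sigma\cap O$, then
\begin{equation}\label{smoothcase}
\partial_{t}H=0\quad\text{on }\Sigma\cap O.
\end{equation}
For $x\in\Sigma\cap O$ write $H(x\cdot(z,t))=H(x)+L(z)+O(|z|^{2}+|t|)$, with $L$ linear on $V$. Every tangent measure of $\nu$ at $x$ is carried by $\ker L\times\br$, so $L=0$ by minimality. Thus $Y_{v}H=0$ on $\Sigma\cap O$, where $Y_{v}$ is the left invariant vector field generated by $(v,0)$, $v\in V$. The same argument, applied to $Y_{v}H$, gives $Y_{v'}Y_{v}H=0$ on $\Sigma\cap O$.

If $V$ is not isotropic, $\partial_{t}$ is a commutator of two such fields, and (\ref{smoothcase}) follows. If $V$ is isotropic, then $Y_{v}=\partial_{v}$, so
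$$
H(x\cdot(z,t))=H(x)+t\,\partial_{t}H(x)+o(|z|^{2}+|t|).
$$
If $\partial_{t}H(x)$ were not zero, the tangent measures at $x$ would be carried by $V\times\{0\}$, which we have excluded. This proves (\ref{smoothcase}).

If $\nu$ is vertically stationary on $\Sigma$ we are done. Otherwise there are $\psi\in\cd$ and a least $j\geq1$ such that $\partial_{t}^{j}F_{\psi}(x)\neq0$ for some $x\in\Sigma$. The function $\partial_{t}^{j-1}F_{\psi}$ is constant on $\Sigma$, and strictly monotone in $t$ near $x$. Hence, for some $\rho>0$, every vertical line meets $\Sigma\cap B(x,4\rho)$ at most once.

Let $\phi\in\cd$ be supported in $[0,\rho^{2}]$, and let $x'\in\Sigma\cap B(x,\rho)$. The compact set $\{x'^{-1}y: y\in\Sigma,\ d(x',y)\leq2\rho\}$ meets the axis only at $0$, so it has positive distance from the singular set of $\phi(N)$. Therefore $F_{\phi}$ is smooth near $x'$. Applying (\ref{smoothcase}) repeatedly, we get $\partial_{t}^{j}F_{\phi}=0$ on $\Sigma\cap B(x,\rho)$, for all $j\geq1$ and all such $\phi$. The kernels $\partial_{t}^{j}[\phi(N)]$ are continuous and compactly supported, so these identities pass to vague limits. Hence a tangent measure of $\nu$ at $x$ which belongs to $\cu$ is vertically stationary at every point of its support.
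\end{proof}

\subsection{Balls with a complex center}

Let us move the center of the ball of radius $r$ from $0$ to $(0,\eps r^{2})$. For small real $\eps$, the squared radius $N_{\eps}$ of the displaced sphere through $(z,t)$ solves
\begin{equation}\label{Neps}
N_{\eps}(z,t)=N\big(z,\,t-\eps N_{\eps}(z,t)\big).
\end{equation}
By Proposition \ref{continuation}, for $x\neq0$ the function $\log N_{\eps}(x)$ extends holomorphically to
$$
\Delta=\{|\eps|<\eps_{0}\}\cup\{\im\eps>0\},
$$
and $\log N_{\eps}-\log N$ is bounded in $x$, locally uniformly in $\eps\in\Delta$. Moreover, for $\im\eps>0$,
\begin{equation}\label{logN}
\log N_{\eps}=\log\zeta-\log(\eps+\gamma_{\eps}),\qquad
|\gamma_{\eps}(x)|\leq1,\quad \im\gamma_{\eps}(x)\geq0,
\end{equation}
where both logarithms on the right have imaginary part in $[0,\pi]$.

Let $\cw$ be the space of entire functions $W(\xi)$ which are $O(e^{-a|\re\xi|})$ on every horizontal strip, for every $a>0$. It is invariant under differentiation, complex translations and multiplication by exponentials. In the integrals below the point $0$ is omitted.

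\begin{lem}\label{constant}
Let $\nu$ be uniformly distributed and vertically stationary at $0$. Then
$$
\int W(\log N_{\eps})\,d\nu=\int W(\log N)\,d\nu,\qquad W\in\cw,\ \eps\in\Delta.
$$
\end{lem}

\begin{proof}
The left hand side is holomorphic on the connected set $\Delta$, because $\nu$ has polynomial growth. It suffices to show that its derivatives vanish at $0$. Equation (\ref{Neps}) gives $\partial_{\eps}N_{\eps}=-N_{\eps}\partial_{t}N_{\eps}$. With $\phi(R)=W(\log R)$, induction yields Lagrange's formula
$$
\partial_{\eps}^{j}[\phi(N_{\eps})]=(-\partial_{t})^{j}[\phi_{j}(N_{\eps})],
\qquad \phi_{j}'(R)=R^{j}\phi'(R).
$$
By stationarity, $\int\partial_{t}^{j}[\psi(N)]\,d\nu=0$ whenever $j\geq1$ and $\psi'\in C_{c}^{\infty}(0,\infty)$. The function $\phi_{j}'$ and its derivatives decay faster than any power at $0$ and at $\infty$, and $|\partial_{t}^{k}N|\leq C_{k}N^{1-k}$ by homogeneity. Cutting off $\phi_{j}'$ and using dominated convergence, we may take $\psi=\phi_{j}$.
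\end{proof}

\begin{prop}\label{axis}
Let $\nu$ be uniformly distributed with exponent $s>0$, and vertically stationary at $0\in\supp\nu$. Then $s\geq2$. If $s>2$, then $\supp\nu$ contains the axis.
\end{prop}

\begin{proof}
Take $\eps=ie^{\ell}$, with $\ell\to+\infty$. We apply Lemma \ref{constant} to $W(\cdot+\log\eps)$, use (\ref{logN}), and expand in $\gamma_{\eps}/\eps$. This gives
\begin{multline}\label{expansion}
\int W(\log N+\ell+i\pi/2)\,d\nu\\
=\int W(\log\zeta)\,d\nu-\frac1\eps\int W'(\log\zeta)\,\gamma_{\eps}\,d\nu+O(e^{-2\ell}).
\end{multline}
The left hand side is $O(e^{-s'\ell/2})$ for every $s'<s$. Hence the first integral on the right vanishes, and the left hand side is $O(e^{-\ell})$. Choosing $W(\xi)=e^{-(\xi-i\pi/2)^{2}}$ we get $\nu\{e^{-\ell-1}\leq N\leq e^{-\ell}\}=O(e^{-\ell})$. As $\nu$ has no atoms, $f(r)=O(r^{2})$ for $r\to0$, so $s\geq2$.

From now on $s>2$, and $c$ denotes small positive constants. By (\ref{expansion}),
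\begin{equation}\label{decay}
\int W'(\log\zeta)\,\gamma_{\eps}\,d\nu=O(e^{-c\ell}).
\end{equation}
For $\rho\leq1\leq R$, the set $\{|z|<\rho\}\cap B(0,R)$ is covered by $O(R^{2}\rho^{-2})$ balls of radius $C\rho$, so its measure is $O(R^{2}\rho^{c})$. Thus the axis is a null set. Moreover the function
$$
b=\log u-\log\zeta
$$
satisfies, for large $a$,
\begin{equation}\label{tails}
\int e^{c|b|}(1+|\zeta|)^{-a}\,d\nu<\infty.
\end{equation}

Set $M_{j}=\int W'(\log\zeta)\,b^{j}\,d\nu$. On $\{|b|\leq\ell/4\}$ we insert in (\ref{decay}) the expansion of $\gamma_{\eps}$ given by Proposition \ref{asymptotics}. By (\ref{tails}), the complement contributes $O(e^{-c\ell})$ both to (\ref{decay}) and to $M_{j}$. Therefore, for every $k\geq0$,
$$
\sum_{j=0}^{k}c_{j}(\ell)M_{j}=O(\ell^{-k-2}),\qquad
c_{j}(\ell)\sim 2i(-1)^{j}\ell^{-j-1}.
$$
By induction, $M_{k}=0$ for all $k$. Given $A\in\cw$ and $L>0$, we may take $W(\xi)=-\int_{0}^{L}A(\xi+\tau)\,d\tau$, so that $W'=A-A(\cdot+L)$. Letting $L\to\infty$, dominated convergence gives
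$$
\int A(\log\zeta)\,b^{k}\,d\nu=0,\qquad A\in\cw,\ k\geq0.
$$

Since $|\im b|\leq\pi$, (\ref{tails}) shows that $\int A(\log\zeta)e^{i\beta b}\,d\nu$ is holomorphic in a strip $|\im\beta|<c$. All its derivatives vanish at $\beta=0$, so it is zero. Replacing $A(\xi)$ by $e^{i\beta\xi}A(\xi)$, we get $\int A(\log\zeta)u^{i\beta}\,d\nu=0$ for all real $\beta$. By uniqueness of the Fourier transform,
$$
\int A(\log\zeta)\,\chi(u)\,d\nu=0,\qquad A\in\cw,\ \chi\in C_{c}(0,\infty).
$$
Taking $A(\xi)=e^{-\eta\xi^{2}-k\xi}$ and $\eta\downarrow0$, we obtain $\int\zeta^{-k}\chi(u)\,d\nu=0$ for all integers $k\geq a$, where $a$ is a fixed large integer.

Let $m$ be the image of $\nu$ in the $(u,t)$ half-plane, and disintegrate it with respect to $u$ into non-zero measures $m_{u}$ on $\br$. For almost every $u$ we have $\int|t+iu|^{-a}dm_{u}(t)<\infty$ and $\int(t+iu)^{-k}dm_{u}(t)=0$ for all $k\geq a$. So the analytic function $\tau\mapsto\int(t+\tau+iu)^{-a}dm_{u}(t)$ vanishes on $\br$.

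The Fourier transform of $(t+iu)^{-a}$ is smooth and non-zero on an open half-line. Hence the Fourier transform of $m_{u}$ vanishes on an open half-line, and, $m_{u}$ being real, it is supported at the origin. Thus $m_{u}$ has a non-zero polynomial density, and $\supp m\supset\{u\}\times\br$ for almost every $u$. Such $u$ can be taken arbitrarily small, because $0\in\supp\nu$. So $\supp m\supset\{0\}\times\br$. Since $(z,t)\mapsto(u,t)$ is proper, $\supp\nu$ contains the axis.
\end{proof}

\subsection{Measures carried by vertical lines}

\begin{prop}\label{product}
Let $\nu$ be uniformly distributed with exponent $s>2$, and let $\supp\nu$ be a union of vertical lines. Then $\nu=\sigma\times\cl^{1}$, where $\cl^{1}$ is Lebesgue measure and $\sigma$ is uniformly distributed in the Euclidean space $\bc^{n}$, with exponent $s-2$.
\end{prop}

\begin{proof}
The vertical translates of $\nu$ have the same support and the same distribution function as $\nu$. By Proposition \ref{known} $(ii)$ they are equal to $\nu$, so $\nu=\sigma\times\cl^{1}$. Since $s>2$, $\sigma$ has no atoms.

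For $\tau>0$ set $k(\tau)=1/\theta$, where $\theta\in(0,\pi)$ solves $U(\theta)=e^{-\tau}$, and set $k(\tau)=0$ for $\tau\leq0$. On $(0,\infty)$ the function $k$ decreases to $1/\pi$, and it is integrable near $0$. For $z\in\supp\sigma$ let $H_{z}(\ell)=\sigma\{z':|z'-z|^{2}<e^{\ell}\}$. Since $\partial_{t}N=\theta$ (Lemma \ref{basic}), integration along vertical lines gives
$$
F_{\phi}(z,0)=2\int_{0}^{\infty}\phi(R)\,(k*dH_{z})(\log R)\,dR.
$$
So $k*dH_{z}$ does not depend on $z\in\supp\sigma$.

Let $H$ be the convolution of a difference $H_{z}-H_{z'}$ with a smooth compactly supported function. Then $H(\ell)\to0$ as $\ell\to-\infty$, and
$$
0=(k*H')(\ell)=\frac{H(\ell)}{\pi}+\int_{0}^{\infty}|k'(\tau)|\,\big(H(\ell)-H(\ell-\tau)\big)\,d\tau.
$$
If $H(\ell_{0})>0$, the right hand side is positive at a point where $H$ attains its maximum on $(-\infty,\ell_{0}]$. The same applies to $-H$, so $H=0$. Hence $H_{z}=H_{z'}$, and $\sigma$ is uniformly distributed. Finally, $f(r)$ is comparable with $r^{2}\sigma(B(z,r))$.
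\end{proof}

\section{Measures with a density}

\subsection{Integrality of the tangential dimensions}

\begin{thm}\label{main}
Under Assumption \ref{ass}, $\subc_{\mu}(x)$ and $\supc_{\mu}(x)$ are integers for every $x\in E$. In particular, if a measure on $(\bh^{n},d)$ satisfies $(\ref{density})$ on a set of positive measure, then $s$ is an integer.
\end{thm}

\begin{proof}
Let $s$ be either tangential dimension, and let $\cu$ be the stable family of Proposition \ref{stable}. If some element of $\cu$ is carried by a horizontal subgroup, then $s$ is an integer by Proposition \ref{known} $(i)$.

Otherwise, by Proposition \ref{stationary}, some $\nu\in\cu$ is vertically stationary at every point of its support. We may assume $s\neq0,2$. Proposition \ref{axis}, applied to the left translates of $\nu$, shows that $s>2$ and that $\supp\nu$ is a union of vertical lines. By Propositions \ref{product} and \ref{known} $(i)$, $s-2$ is an integer.

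Under (\ref{density}) both tangential dimensions are equal to $s$, which gives the last statement.
\end{proof}

Marstrand's theorem on flat tangent measures extends as well.

\begin{cor}\label{flat}
Let $\mu$ be a measure on $(\bh^{n},d)$. At almost every point where $(\ref{density})$ holds, some tangent measure of $\mu$ is a Haar measure of a homogeneous subgroup.
\end{cor}

\begin{proof}
The case $s=0$ is trivial. By \cite[Proposition 2.15]{Mat2}, for almost every $x$ the following holds: if $\nu$ is tangent to $\mu$ at $x$ and $y\in\supp\nu$, then all tangent measures of $\nu$ at $y$ are tangent to $\mu$ at $x$. Together with Lemma \ref{tangents}, this shows that the tangent measures of $\mu$ at $x$ with distribution function $r^{s}$ form a stable family.

Let $\nu$ be the element given by Proposition \ref{stationary}. If $\nu$ is carried by a horizontal subgroup, we blow up at the point given by Proposition \ref{known} $(i)$. Otherwise $s\geq2$. If $s>2$, then $\nu=\sigma\times\cl^{1}$, and we blow up above the corresponding point of $\supp\sigma$.

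If $s=2$, take in (\ref{expansion}) the Gaussian $W$ used there. The left hand side is then a positive multiple of $e^{-\ell}$. Off the axis $\gamma_{\eps}\to0$, by Proposition \ref{asymptotics}. So the axis has positive $\nu$-measure. At a density point of the axis the tangent measures of $\nu$ are carried by the axis and have distribution function $cr^{2}$, hence they are multiples of $\cl^{1}$.
\end{proof}

\subsection{A counterexample}

A {\it homogeneous distance} on $\bh^{n}$ is a left invariant distance which is multiplied by $r$ under $D_{r}$. We now show that Theorem \ref{main} fails for some of them. The abstract metric space that we embed is a snowflake of the totally disconnected $1$-uniform space of Bate \cite{Ba}, multiplied by a Euclidean space.

Let $s=k+p$, with $k\geq0$ an integer and $1<p<2$, and set $\lambda=2^{-1/p}$, so that $\lambda^{2}<1/2$. Let $m$ be a large integer and $n=m+k$. We write the points of $\bh^{n}$ as $(v,w,y,t)$, where $z=(v,w)+iy$, $v\in\br^{m}$, $w\in\br^{k}$, $y\in\br^{n}$. The space $\br^{m}$ has basis $e_{0},\dots,e_{m-1}$ and carries the $\ell^{p}$ norm $\|\cdot\|$.

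A {\it word} is a sequence $a\in\{0,\pm1\}^{\bz}$ which vanishes for all sufficiently negative indices. We set
$$
v(a)=\sum_{j}a_{j}\lambda^{j}e_{j\bmod m},\qquad
t(a)=\sum_{j}a_{j}\lambda^{2j},\qquad
\rho(a)=\Big(\sum_{j}|a_{j}|2^{-j}\Big)^{1/p}.
$$
In the following estimates $m$ is large, and the implied constants depend only on $p$. If the first non-zero entry of $a$ has index $i$, then
\begin{equation}\label{word1}
\rho(a)\asymp\lambda^{i},\qquad |t(a)|\asymp\lambda^{2i},\qquad
\|v(a)\|=(1+O(\lambda^{m}))\rho(a).
\end{equation}
If $a$ and $a'$ first differ at the index $i$, then
\begin{equation}\label{word2}
\begin{gathered}
\|v(a)-v(a')\|\asymp\lambda^{i},\qquad t(a)-t(a')=O(\lambda^{2i}),\\
\rho(a)^{p}-\rho(a')^{p}=O(\lambda^{pi}).
\end{gathered}
\end{equation}

We consider three kinds of {\it steps}, each with a {\it cost}:
\begin{itemize}
\item[$(1)$] $(c\,v(a),w,0,c^{2}t(a))$, with $a$ a word and $c\geq0$, of cost $\max\{c\rho(a),|w|\}$;
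\item[$(2)$] $(v,0,0,0)$, of cost $\|v\|$;
\item[$(3)$] $(0,0,y,0)$, of cost $m|y|$.
\end{itemize}
Let $d'(x,x')$ be the infimum of the total cost of the finite products of steps equal to $x^{-1}x'$. This function is symmetric, left invariant and homogeneous, and satisfies the triangle inequality. A step of cost $r$ lies in $\overline{B}(0,C_{m}r)$. Conversely, a point of the unit ball is the product of three bounded steps and a commutator of two more. So $d'$ is a homogeneous distance, bi-Lipschitz equivalent to $d$.

\begin{lem}\label{noshortcut}
If $m$ is large enough, then for every word $a$ and every $w\in\br^{k}$,
$$
d'\big(0,(v(a),w,0,t(a))\big)=\max\{\rho(a),|w|\}.
$$
\end{lem}

\begin{proof}
The inequality $\leq$ is clear, and so is the lower bound $|w|$. Suppose that, for a sequence $m\to\infty$, some point $(v(a),w,0,t(a))$ is a product of steps of costs $r_{j}>0$ with
$$
\sum_{j}r_{j}<\rho:=\rho(a).
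$$
Shifting a word amounts to a dilation and a cyclic permutation of coordinates, which preserve the family of steps and rescale all costs. So we may assume that the first non-zero entry of $a$ has index $0$. Then $\rho\asymp|t(a)|\asymp1$. If $v_{j}$, $t_{j}$ are the coordinates of the steps, the group law gives
\begin{equation}\label{sums}
v(a)=\sum_{j}v_{j},\qquad
t(a)=\sum_{j}t_{j}+O\Big(\frac1m\sum_{j\text{ of kind }(3)}r_{j}\Big).
\end{equation}

We shall use the following observation. Assume that $\|c\,v(a')-v(a)\|=o(1)$, with $c\geq0$. Shift $a'$ by a multiple of $m$, changing $c$ accordingly, so that its first non-zero entry has index $i'\in[0,m)$. Then
\begin{equation}\label{decode}
c=1+o(1),\quad\text{and the first index where $a$, $a'$ differ tends to }\infty.
\end{equation}
Indeed $c\lambda^{i'}\asymp1$, and up to $o(1)$ the coordinates of $c\,v(a')$ are the numbers $c\,a'_{j}\lambda^{j}$, $i'\leq j<i'+m$. The largest in modulus is in position $i'$, and the others are smaller by a factor $\lambda$ at least. The same holds for $v(a)$, with position $0$. Hence $i'=0$, $c=1+o(1)$, and eventually $a'_{j}=a_{j}$ for every fixed $j$.

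We first show that one step carries almost all the cost. Let $\Lambda$ be a functional of norm one with $\Lambda(v(a))=\|v(a)\|$. By (\ref{word1}), $\|v_{j}\|\leq(1+C\lambda^{m})r_{j}$, and
$$
\sum_{j}r_{j}\big(1+C\lambda^{m}-\Lambda(v_{j}/r_{j})\big)\leq(1+C\lambda^{m})\rho-\|v(a)\|=o(1),
$$
where all terms are non-negative. By the uniform convexity of $\ell^{p}$, after discarding steps of total cost $o(1)$ we have $\|v_{j}/r_{j}-v(a)/\rho\|=o(1)$, uniformly in $j$.

Let $G$ be the set of the remaining steps of kind $(1)$. By (\ref{decode}), $t_{j}/r_{j}^{2}=t(a)/\rho^{2}+o(1)$ uniformly on $G$. Steps of the other kinds have $t_{j}=0$, and $t_{j}=O(r_{j}^{2})$ always. So (\ref{sums}) gives $\sum_{j\in G}r_{j}^{2}=\rho^{2}+o(1)$. Since $\sum r_{j}<\rho$, one step of $G$ has cost $\rho-o(1)$.

Let $c\,v(a')$ and $c^{2}t(a')$ be the $v$ and $t$ coordinates of this step, normalized so that (\ref{decode}) holds. Let $i\leq\infty$ be the first index where $a$ and $a'$ differ, and let $\kappa=o(1)$ be the total cost of all the other steps. By (\ref{sums}),
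$$
\|v(a)-c\,v(a')\|=O(\kappa),\qquad t(a)-c^{2}t(a')=O(\kappa^{2}+\kappa/m)=o(\kappa).
$$
The second estimate and (\ref{word2}) give $c-1=o(\kappa)+O(\lambda^{2i})$. The first then gives $\lambda^{i}=O(\kappa)+O(\lambda^{2i})$, hence $\lambda^{i}=O(\kappa)$. Therefore $c-1=o(\kappa)$ and, since $p>1$, $\rho(a')-\rho=O(\kappa^{p})=o(\kappa)$. For large $m$ the total cost is at least
$$
c\rho(a')+\kappa=\rho+\kappa+o(\kappa)\geq\rho,
$$
a contradiction.
\end{proof}

\begin{thm}\label{counter}
Let $s>1$ be a non-integer. For all sufficiently large $n$ there are a homogeneous distance $d'$ on $\bh^{n}$ and a measure $\mu$ such that
$$
\mu(B_{d'}(x,r))=r^{s},\qquad x\in\supp\mu,\quad r>0.
$$
In particular Marstrand's theorem fails in $(\bh^{n},d')$.
\end{thm}

\begin{proof}
The words with entries $0,1$ form a locally compact group $K$ under addition modulo $2$. Normalize its Haar measure so that $a\mapsto\sum a_{j}2^{-j}$ sends it to Lebesgue measure on $[0,\infty)$. The entries $|a_{j}-a'_{j}|$ are those of the sum modulo $2$, so $\{a'\in K:\rho(a'-a)<r\}$ has measure $r^{p}$ for every $a\in K$.

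The subgroup $\{y=0\}$ of $\bh^{n}$ is a vector group. By Lemma \ref{noshortcut}, the map $(a,w)\mapsto(v(a),w,0,t(a))$ is therefore an isometry of $K\times\br^{k}$, with the distance $\max\{\rho(a-a'),|w-w'|\}$, onto a closed subset of $(\bh^{n},d')$. We take for $\mu$ the image of the product of the Haar measure and Lebesgue measure, the latter normalized on the unit ball of $\br^{k}$.
\end{proof}

\begin{rmk}
$(i)$ For $k=0$, the words of $K$ vanishing at negative indices give a self-similar Cantor set, generated by two similarities of $(\bh^{n},d')$ of ratio $\lambda$. The support of $\mu$ is a tangent set of it at $0$, of the form described in \cite[Section 2]{GI1}.

$(ii)$ The range of $s$ cannot be enlarged. Assume that $\mu(B(x,r))=r^{s}$ on the support, with $s>0$, in any metric space. If $x$, $y$ are points of the support at distance $r>0$, then $B(y,\eta)\subset B(x,r+\eta)\setminus B(x,r-\eta)$. So $\eta^{s}=O(\eta)$ as $\eta\to0$, and $s\geq1$.

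$(iii)$ The construction needs $n$ large. We do not know whether Marstrand's theorem holds for every homogeneous distance on $\bh^{1}$, or for the Carnot--Carath\'eodory distance of every Carnot group.
\end{rmk}

\section{Appendix}

This section contains the facts on $N$, $g$ and $N_{\eps}$ used above. The functions $U$, $P$, $g$ of (\ref{UP}) are entire. A direct computation gives
\begin{equation}\label{derivatives}
P'=2J\cos\theta,\qquad U'=-2J\sin\theta,\qquad P\sin\theta+U\cos\theta=\frac{\sin\theta}{\theta},
\end{equation}
where $J(\theta)=(\sin\theta-\theta\cos\theta)/\theta^{3}$. The function $J$ is positive on $[-\pi,\pi]$. Its zeros are those of the Bessel function of order $3/2$ other than $0$, so they are all real \cite[\S15.25]{Wa}.

\begin{lem}\label{basic}
$(i)$ $N$ is a real analytic function of $(|z|,t)$ on $([0,\infty)\times\br)\setminus\{0\}$, up to the boundary, and $\partial_{t}N=\theta$. In particular $N$ is smooth off the axis.

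$(ii)$ For $\im\theta\leq0$ we have $|g|\leq1$, $\im g\geq0$, and $g(\theta)=1/\theta+O(|\theta|^{-2})$ at infinity.
\end{lem}

\begin{proof}
$(i)$. By (\ref{cc}), $(|z|,t)=(r\sin\theta/\theta,\,r^{2}P(\theta))$, with $N=r^{2}$. The Jacobian of this map with respect to $(r,\theta)$ is $2r^{2}J(\theta)$, which is positive for $r>0$ and $|\theta|\leq\pi$. This gives analyticity. For fixed $u>0$ we have $N=u/U$ and $t=uP/U$, and (\ref{derivatives}) gives $(1/U)'=\theta\,(P/U)'$.

$(ii)$. We have
$$
g(\theta)=\frac1\theta+\frac{i(1-e^{-2i\theta})}{2\theta^{2}}
=2i\int_{0}^{1}(1-\tau)e^{-2i\theta\tau}\,d\tau,
$$
which gives the first and the last claim. The bounded harmonic function $\im g$ equals $U\geq0$ on the real line, so it is non-negative below it.
\end{proof}

For $\im\theta<0$ we set $q=2i\theta$, so that $\re q>0$, and
$$
S(q)=q-2\log q+2\log(1-e^{-q}),
$$
with principal logarithms. Then
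\begin{equation}\label{S}
e^{S(q)}=U(\theta),\qquad |\im S(q)-\im q|\leq2\pi.
\end{equation}
Since $S$ is real for $q>0$, and $U>0$ on $(-\pi,\pi)$, the boundary values of $S$ for $\theta\in(-\pi,\pi)$ are real.

\begin{prop}\label{continuation}
There is $\eps_{0}>0$ such that, for every $x\neq0$, the function $\log N_{\eps}(x)$ defined by $(\ref{Neps})$ extends holomorphically to $\Delta=\{|\eps|<\eps_{0}\}\cup\{\im\eps>0\}$. The difference $\log N_{\eps}-\log N$ is bounded in $x$, locally uniformly in $\eps\in\Delta$, and $(\ref{logN})$ holds for $\im\eps>0$. If moreover $u>0$, then $\gamma_{\eps}=g(\theta_{\eps})$, where $\im\theta_{\eps}<0$ and
\begin{equation}\label{Sequation}
S(2i\theta_{\eps})=\log u-\log\zeta+\log(\eps+\gamma_{\eps}).
\end{equation}
\end{prop}

\begin{proof}
By Lemma \ref{basic} $(i)$, the holomorphic implicit function theorem applies to (\ref{Neps}) on the compact arc $\{N=1\}$ of the $(|z|,t)$ half-plane. By homogeneity we get $N_{\eps}$ for $|\eps|<\eps_{0}$ and all $x\neq0$, analytic in $(\eps,|z|,t)$, with $|N_{\eps}/N-1|<1/2$. On the axis $N_{\eps}=t/(\eps\pm1/\pi)$, with the sign of $t$, so (\ref{logN}) holds there with $\gamma_{\eps}=\pm1/\pi$.

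Let $u>0$. For small real $\eps$, equations (\ref{cc}) and (\ref{Neps}) read
$$
u=N_{\eps}U(\theta_{\eps}),\qquad \zeta=N_{\eps}(\eps+g(\theta_{\eps})).
$$
Thus $\theta_{\eps}$ solves $\Phi(\theta_{\eps})=\eps$, where
$$
\Phi=\frac tu\,U-P=\frac\zeta u\,U-g,\qquad
\Phi'=-2J\Big(\frac tu\sin\theta+\cos\theta\Big).
$$
The entire function $\Phi$ is real on $\br$, and all its critical points are real. By (\ref{derivatives}), $\Phi'(\theta_{0})=-2J(\theta_{0})\theta_{0}/\sin\theta_{0}<0$. So the local inverse $\eps\mapsto\theta_{\eps}$ sends a small upper half-disc into the lower half-plane.

We claim that this inverse can be continued along every path in $\{\im\eps>0\}$. The lifted path cannot reach or accumulate at a real point, where $\Phi$ is real. At a non-real accumulation point $\Phi$ is locally invertible, and the continuation goes on.

The remaining possibility is that $\theta\to\infty$ in the lower half-plane while $\Phi(\theta)\to\eps_{1}\neq0$. In that case $g(\theta)\to0$, so $U(\theta)$ has the finite non-zero limit $u\eps_{1}/\zeta$. Then its continuous logarithm $S(q)$ converges. By (\ref{S}), $\im q$ stays bounded, so $\re q\to\infty$ and $S(q)\to\infty$, which is absurd. This proves the claim.

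By the monodromy theorem, $\theta_{\eps}$ is a holomorphic map from the upper to the lower half-plane. Set $\gamma_{\eps}=g(\theta_{\eps})$, and define $\log N_{\eps}$ by (\ref{logN}). This continues the function defined near $0$, since $\arg g(\theta_{0})=\arg\zeta$. The required bounds follow from Lemma \ref{basic} $(ii)$, which gives $\im\eps\leq|\eps+\gamma_{\eps}|\leq|\eps|+1$. Finally, the two sides of (\ref{Sequation}) are continuous logarithms of $U(\theta_{\eps})$, and both have a real limit as $\eps\to0$. So they coincide.
\end{proof}

\begin{prop}\label{asymptotics}
Let $\eps=ie^{\ell}$ and $b=\log u-\log\zeta$. There are numbers $c_{j}(\ell)$, with $c_{j}(\ell)\sim2i(-1)^{j}\ell^{-j-1}$ as $\ell\to+\infty$, such that for every $k\geq0$
$$
\gamma_{\eps}=\sum_{j=0}^{k}c_{j}(\ell)\,b^{j}+O\big(\ell^{-k-2}(1+|b|)^{k+1}\big),
$$
uniformly on the set where $u>0$ and $|b|\leq\ell/4$.
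\end{prop}

\begin{proof}
On the disc $|q-\ell|\leq3\ell/4$ we have $S(q)=q+O(\log\ell)$. By Rouch\'e's theorem, for large $\ell$, $S$ takes there each value $\xi$ with $|\xi-\ell|<\ell/2$ exactly once, at a point $q(\xi)=\xi+O(\log\ell)$. By Lemma \ref{basic} $(ii)$, the holomorphic function $\Gamma(\xi)=g(q(\xi)/2i)$ satisfies
$$
\Gamma(\xi)=\frac{2i}{\xi}+O\Big(\frac{\log\ell}{\ell^{2}}\Big),\qquad |\xi-\ell|<\ell/2.
$$
Let $c_{j}(\ell)$ be its Taylor coefficients at $\ell+i\pi/2$. Cauchy's estimates give the stated asymptotics, and also $\Gamma^{(j)}=O(\ell^{-j-1})$ for $|\xi-\ell|\leq\ell/3$.

Now let $|b|\leq\ell/4$ and $q=2i\theta_{\eps}$. By (\ref{Sequation}),
$$
S(q)=\ell+i\pi/2+b+O(e^{-\ell}).
$$
Since $|\im b|\leq\pi$, (\ref{S}) shows that $\im q$ is bounded. As $|U(\theta_{\eps})|\geq e^{\ell/2}$, it follows that $\re q\to\infty$, and so $S(q)/q\to1$, uniformly. Hence $|q-\ell|<3\ell/4$ for large $\ell$, and
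$$
\gamma_{\eps}=\Gamma(S(q))=\Gamma(\ell+i\pi/2+b)+O(e^{-\ell}).
$$
Taylor's formula concludes the proof.
\end{proof}

\end{document}
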